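\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Approximating iterates on Calabi--Yau manifolds]{The cost of approximating Hamiltonian iterates on symplectic Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
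Let $\phi\neq\mathrm{id}$ be a Hamiltonian diffeomorphism of a closed symplectic manifold whose real first Chern class vanishes. We use $\ZZ/p$-equivariant Floer cohomology to show that every Hamiltonian isotopy ending within a fixed small Hofer distance of $\phi^k$ has $C^1$-length at least linear in $k$. If $\phi$ has sublinear Hofer growth, every map Hofer-close to a large prime iterate $\phi^p$ has fixed points whose mean indices differ by at least a fixed multiple of $p$. On these manifolds the results answer, in a common stronger form, Polterovich's questions on distortion and on recurrence.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold and let $\Ham(M,\omega)$ be its group of Hamiltonian diffeomorphisms. Fix a Riemannian metric on $M$. For $\psi\in\Ham(M,\omega)$ put
$$
\|\psi\|:=\inf_K\int_0^1\osc K_t\,dt,\qquad
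L(\psi):=\inf_K\int_0^1\|X_{K_t}\|_{C^1}\,dt,
$$
where $\osc=\max-\min$ and $K$ runs over the Hamiltonians generating $\psi$. The first quantity is the \emph{\textbf{Hofer norm}}, which defines the bi-invariant metric $d(\phi,\psi)=\|\phi^{-1}\psi\|$. We call the second the \emph{\textbf{length}} of $\psi$. It is subadditive, and $\|\psi\|\leq \mathrm{const}\cdot L(\psi)$.

Clearly $L(\phi^k)\leq kL(\phi)$. There are two classical ways in which $\phi^k$ could be reached at a much smaller cost. The map $\phi$ could be \emph{\textbf{distorted}}, meaning that $\phi^k$ is a word of length $o(k)$ in finitely many Hamiltonian diffeomorphisms. Or it could be \emph{\textbf{recurrent}}, meaning that $\phi^k$ comes arbitrarily close to the identity, as the elements of a Hamiltonian circle action do.

The problem of excluding these phenomena goes back to Polterovich \cite{P}, who studied distortion on symplectically aspherical manifolds by means of the action spectrum. His question on Hofer recurrence is discussed in \cite{AlS}; see also \cite{GG}. Alizadeh and Shelukhin \cite{AlS} excluded recurrence on surfaces of positive genus, and for autonomous flows on symplectically hyperbolic manifolds. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} treated generic maps. In unpublished work described in \cite{AlS} (see also \cite{Sh}), Shelukhin and Wilkins excluded recurrence along \emph{prime} iterates when $\omega(A)c_1(A)\leq0$ for all $A\in\pi_2(M)$. For maps of finite order see \cite{AtS}.

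We ask what happens when both savings are allowed at once: can a short isotopy end \emph{near} $\phi^k$? Excluding distortion and recurrence separately does not decide this, because every Hofer ball contains maps of arbitrarily large length. We show that the answer is negative when $(M,\omega)$ is \emph{\textbf{symplectic Calabi--Yau}}, that is, $c_1(M)=0$ in $H^2(M;\RR)$. Examples are linear symplectic tori, K3 surfaces, and all K\"ahler Calabi--Yau and hyperk\"ahler manifolds. The class $[\omega]$ may be irrational and need not vanish on $\pi_2(M)$.

\subsection{Constructions and main results}
From now on $(M^{2n},\omega)$ is a closed connected symplectic Calabi--Yau manifold. Write $\gamma_p$ for the spectral norm with coefficients in $\FF_p$, and set $\gamma_*(\phi):=\inf_p\gamma_p(\phi)$. This number is positive for $\phi\neq\mathrm{id}$ (Lemma~\ref{lem:positive}).

\begin{thm}\label{thm:length}
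Let $\phi\in\Ham(M,\omega)$ and $0<\ve<\gamma_*(\phi)/4n$. There is $c>0$ such that, for all sufficiently large integers $k$ and all $\psi\in\Ham(M,\omega)$,
$$
d(\psi,\phi^k)<\ve\quad\Longrightarrow\quad L(\psi)\geq ck.
$$
\end{thm}

No non-degeneracy is assumed, and $\phi$ need not be autonomous. The theorem follows from a statement about fixed points.

\begin{defn}
The \textbf{index spread} $I(\psi)$ of $\psi\in\Ham(M,\omega)$ is the supremum of the differences between the mean Conley--Zehnder indices of its contractible fixed points.
\end{defn}

We recall in Section~\ref{sub:index} why this is well defined.

\begin{thm}\label{thm:spread}
Let $\phi$ and $\ve$ be as in Theorem~\ref{thm:length}, and suppose that $\|\phi^k\|/k\to0$. There is $c>0$ such that, for all sufficiently large primes $p$ and all $\theta\in\Ham(M,\omega)$,
$$
d(\theta,\phi^p)<\ve\quad\Longrightarrow\quad I(\theta)\geq cp.
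$$
\end{thm}

\begin{rem}
Theorem~\ref{thm:length} fails on every manifold with a non-trivial Hamiltonian circle action. The growth assumption in Theorem~\ref{thm:spread} is needed too: the flow of a function of one coordinate on the two-torus has index spread zero at all times. Our argument does not cover aspherical manifolds with non-zero real first Chern class.
\end{rem}

Let us outline the proof. The group $\ZZ/p$ acts on the Floer theory of $\phi^p$. A Steenrod power argument shows that the unit, extended equivariantly over a sphere of dimension about $2np$, detects $p$ times the spectral invariant of $\phi$. This mechanism comes from the work of Seidel \cite{Se2}, Shelukhin--Zhao \cite{ShZ} and Wilkins \cite{W}; see \cite{BSWX} for recent applications. Its use to bound prime iterates from below is due to Shelukhin and Wilkins.

We let the Hamiltonian vary over the cells of the sphere, in such a way that all the higher components of the unit vanish for degree reasons. On cells of dimension larger than about $I(\theta)$ we use a Hamiltonian generating $\theta$, at a cost of $\ve$ per dimension. The remaining cells are the main difficulty. Treating them in the same way with a Hamiltonian generating the identity would cost about $I(\theta)\cdot\|\phi^p\|$, which is too much. We instead cut the time circle into blocks of a fixed length $q$ and close up the flow on each block. The pattern of blocks is read off from a trigonometric polynomial. This reduces the cost to a multiple of $I(\theta)$ plus a small multiple of $p$.

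\subsection{Organization of the paper.}
Section~2 fixes the conventions for Floer cohomology and spectral invariants and contains the index estimates. In Section~3 we construct the equivariant complexes and the block patterns, and prove the two theorems. Section~4 gives applications to distortion and recurrence.

\section{Symplectic preliminaries.}

\subsection{Floer cohomology.}\label{sub:floer}
The analytic foundations that we use are those of \cite{HS}, \cite{PSS} and \cite[Chapter 12]{MS}. Our signs and weights are modelled on \cite{V}.

A Hamiltonian of period $\ell$ is a smooth function $K$ on $\RR/\ell\ZZ\times M$. Its vector field is given by $\omega(X_{K_t},\cdot)=dK_t$, and $K$ generates the time-$\ell$ map of this field. The inverse map is generated by $\overline K_t:=-K_{-t}$. If $H$ has period $1$, then $H^{(p)}$ is the same function regarded as having period $p$. For Hamiltonians of period $\ell$ and $b\in\RR$ put
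$$
\rho(K,K'):=\int_0^\ell\max_M(K_t-K'_t)\,dt,\qquad K[b]:=K+b/\ell .
$$
The function $\rho$ satisfies the triangle inequality and may be negative.

Fix a prime $p$. Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\FF_p$ and real $\lambda_i\to+\infty$, and let $\nu$ be the valuation given by the least exponent. For non-degenerate $K$, the complex $CF^*(K)$ is the $\Lambda$-vector space with a basis indexed by the contractible $\ell$-periodic orbits. It is $\ZZ$-graded, since $c_1$ vanishes on spheres, and its cohomology is $H^*(M;\Lambda)$. The valuation of a vector or of a linear map is the least valuation of its entries.

In all the operations below, a solution $u$ of Floer's equation on a punctured sphere is counted with the weight $T^{E(u)}$, where
$$
E(u):=\int u^*\omega+\sum_{\text{outputs }(K,x)}\int K_t(x(t))\,dt-\sum_{\text{inputs }(K,x)}\int K_t(x(t))\,dt .
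$$
Define the \emph{\textbf{loss}} of a homotopy $(K^s)$, running from the input to the output, to be $\iint\max_M(-\partial_sK^s_t)\,ds\,dt$. By the energy identity, every solution of the continuation equation satisfies $E(u)\geq-\mathrm{loss}$. The loss is convex in the homotopy and additive under concatenation. A linear homotopy from $K$ to $K'$ has loss $\rho(K,K')$.

We shall count solutions in families of large dimension. The treatment of sphere bubbles in \cite{HS} applies without change. Indeed, all spheres have Chern number zero, so replacing a bubble by the underlying simple sphere does not change the index. Hence bubbling has codimension at least two in a generic family of any dimension. All signs come from coherent orientations.

\subsection{Spectral invariants.}
Counting planes with one output gives a cocycle $e_K\in CF^0(K)$, whose class is the unit. Put
$$
v(K):=\sup\{\nu(x)\mid x\in CF^0(K)\text{ is cohomologous to }e_K\}.
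$$
Continuation maps preserve the unit, so
\begin{equation}\label{eq:lip}
v(K')\geq v(K)-\rho(K,K'),\qquad v(K[b])=v(K)+b .
\end{equation}
In particular $v$ extends continuously to all Hamiltonians. Up to sign conventions it is the spectral invariant of the unit \cite{Sch}, \cite{Oh}. The spectral norm of the map $\phi$ generated by $K$ is
$$
\gamma_p(\phi):=-v(K)-v(\overline K).
$$

This depends only on $\phi$. Indeed, the Seidel element \cite{Se1} of a Hamiltonian loop is homogeneous and invertible in the quantum cohomology ring. Here that ring is non-negatively graded with degree zero part $\Lambda$, so the Seidel element is a scalar. Composing with a loop therefore changes $v(K)$ and $v(\overline K)$ by opposite constants \cite[Section 12.5]{MS}.

We use two standard properties. First, $\gamma_p$ is a conjugation-invariant norm bounded above by the Hofer norm. Second, if $h$ is a Morse function, then the map generated by $\delta h$ has spectral norm $\delta\osc h$ for all $\delta>0$ below a threshold that does not depend on $p$.

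\begin{lem}\label{lem:positive}
If $\phi\neq\mathrm{id}$, then $\gamma_*(\phi)>0$.
\end{lem}

\begin{proof}
Take a non-zero function $f$ supported in a ball displaced by $\phi$, and let $h=f\circ\phi^{-1}-f$. The map $\chi_\delta$ generated by $\delta h$ is the commutator of $\phi$ with the map generated by $\delta f$. Hence $\gamma_p(\chi_\delta)\leq2\gamma_p(\phi)$. Choose a Morse function $h'$ with $\osc(h-h')\leq\frac14\osc h$. For a small $\delta$ independent of $p$, comparison with $\delta h'$ by \eqref{eq:lip} gives $\gamma_p(\chi_\delta)\geq\frac12\delta\osc h$.
\end{proof}

\subsection{Index estimates.}\label{sub:index}
Every contractible periodic orbit has a mean index $\Delta$, which here does not depend on a capping disc. It depends continuously on the linearized flow, and it differs by at most $n$ from the Conley--Zehnder index of a non-degenerate orbit \cite{SZ}. A Hamiltonian loop has contractible orbits \cite[Section 9.1]{MS}, and composing with it shifts all mean indices by the same even integer. So $I(\theta)$ depends only on $\theta$. Note that $I(\theta^{-1})=I(\theta)$.

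\begin{lem}\label{lem:window}
Let $K$ generate $\theta$, and let $K'$ be non-degenerate and sufficiently $C^2$-close to $K$. Then $CF^j(K')=0$ for $j<-I(\theta)-2$. If $\theta=\mathrm{id}$, then $CF^j(K')=0$ for $j<0$.
\end{lem}

\begin{proof}
By compactness, the mean index of each contractible orbit of $K'$ differs by less than $1$ from that of some contractible orbit of $K$. So the degrees of the generators lie in an interval of length $2n+I(\theta)+2$. If $\theta=\mathrm{id}$, all mean indices of $K$ equal the same integer, and the degrees, being integers, lie in an interval of length $2n$. In both cases the interval contains $2n$, because $H^{2n}(M;\Lambda)\neq0$.
\end{proof}

\begin{lem}\label{lem:IL}
There is a constant $C_M$ such that $I(\theta)\leq C_M(L(\theta)+1)$ for all $\theta\in\Ham(M,\omega)$.
\end{lem}

\begin{proof}
Choose a compatible almost complex structure. Since $c_1(M)$ is torsion, some power $(\det_\CC TM)^{\otimes r}$, $r\geq1$, has a unit section $\sigma$. Let $\theta_t$ be a Hamiltonian isotopy and let $x\in M$. The unitary part of $d_x\theta_t$ sends $\sigma(x)$ to $e^{i\pi r\alpha(t)}\sigma(\theta_tx)$, where $\alpha$ is continuous and $\alpha(0)=0$.

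The winding of the determinant of the unitary part is a quasi-morphism on the universal cover of the linear symplectic group, and its homogenization is the mean index \cite{BG}, \cite{SZ}. Hence the final value of $\alpha$ is additive under concatenation up to a universal error. For a contractible orbit it also differs from $\Delta$ by a universal error, since $\sigma$ extends over any capping disc.

If $\int\|X_{K_t}\|_{C^1}dt\leq1$, then $d\theta_t$ is uniformly bounded and $|\alpha'(t)|\leq\mathrm{const}\cdot\|X_{K_t}\|_{C^1}$, so $\alpha$ is uniformly bounded. It remains to cut an isotopy ending at $\theta$ into at most $L(\theta)+2$ such pieces.
\end{proof}

\section{Prime iterates.}

Our goal is the following estimate.

\begin{prop}\label{prop:main}
Let $\phi\in\Ham(M,\omega)$, let $q\geq3$ be an integer and let $\eta>\|\phi^q\|/q$. There is a constant $C$ with the following property. If $\ve>0$, $p$ is a prime, $d(\theta,\phi^p)<\ve$ and $p\geq C(I(\theta)+1)$, then
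$$
\gamma_p(\phi)\leq 4n\ve+5\eta+C\,\frac{I(\theta)+1}{p}.
$$
\end{prop}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:spread}} (assuming Proposition~\ref{prop:main})]
Choose $\eta\in(0,1)$ with $4n\ve+6\eta<\gamma_*(\phi)$, and then $q\geq3$ with $\|\phi^q\|<\eta q$. If $d(\theta,\phi^p)<\ve$ and $C(I(\theta)+1)\leq\eta p$, the proposition gives $\gamma_p(\phi)\leq4n\ve+6\eta$, which is impossible. Thus $I(\theta)>\eta p/C-1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:length}}]
Suppose that the theorem fails. Then there are $k_i\to\infty$ and $\psi_i$ with $d(\psi_i,\phi^{k_i})<\ve$ and $L(\psi_i)=o(k_i)$. It follows that $\|\phi^{k_i}\|=o(k_i)$, and so $\|\phi^k\|/k\to0$ by subadditivity.

By the prime number theorem there are primes $p_i=k_i+r_i$ with $0\leq r_i=o(k_i)$. Put $\theta_i=\psi_i\phi^{r_i}$. Then $d(\theta_i,\phi^{p_i})<\ve$ and
$$
L(\theta_i)\leq L(\psi_i)+r_iL(\phi)=o(p_i).
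$$
Lemma~\ref{lem:IL} gives $I(\theta_i)=o(p_i)$, which contradicts Theorem~\ref{thm:spread}.
\end{proof}

\subsection{Monotone systems and the equivariant unit.}
Let $p$ be an odd prime, let $G=\ZZ/p$ with generator $g$, and put $N=n(p-1)$. The group acts on Hamiltonians of period $p$ by $(gK)_t=K_{t+1}$. This action preserves $\rho$ and fixes every $H^{(p)}$.

Let $B\subset\CC^{N+1}$ be the unit sphere, equipped with a free unitary action of $G$ and a $G$-invariant Morse--Smale pair. Write $|c|$ for the index of a critical point $c$. Write $c'\prec c$ if $c'\neq c$ and some possibly broken negative gradient line runs from $c$ to $c'$. We use the compactifications, by broken lines, of the following spaces:
\begin{itemize}
\item $\cM(c,c')$, the unparametrized lines from $c$ to $c'$, of dimension $|c|-|c'|-1$;
\item $\cW(c)$, the unstable manifold of $c$, of dimension $|c|$;
\item $\cP(c,c')$, the lines from $c$ to $c'$ with a marked point, of dimension $|c|-|c'|$, where $\cP(c,c)$ is a point.
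\end{itemize}

\begin{defn}
A \textbf{monotone system} assigns to each critical point $c$ a non-degenerate Hamiltonian $K_c$ of period $p$, so that $K_{gc}=gK_c$, and $\rho(K_{c'},K_c)<0$ whenever $c'\prec c$.
\end{defn}

A monotone system has a Floer complex, built as in \cite{Hu}, \cite{Se2}, \cite{ShZ}. To each point of $\cM(c,c')$ assign a homotopy from $K_{c'}$ to $K_c$ of negative loss, so that broken lines correspond to concatenations. This is possible by induction on dimension, since negative loss is a convex condition preserved by concatenation. It is also an open condition, so the data can be perturbed.

We make all choices equivariantly, including those of almost complex structures. This does not obstruct transversality, because $G$ permutes the critical points freely. Counting rigid solutions in these families gives maps
$$
D_{c,c'}:CF^j(K_{c'})\to CF^{j+1-|c|+|c'|}(K_c).
$$
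Together with the Floer differentials they form a differential on
$$
\cC^j:=\Big(\bigoplus_cCF^{j-|c|}(K_c)\Big)^G .
$$

Next, over $\cW(c)$ choose Floer data on the plane with output $K_c$. Over a face $\cM(c,c')\times\cW(c')$ we require the data to break into the plane for $c'$ followed by the homotopy chosen above. Counting rigid solutions gives elements $e_c\in CF^{-|c|}(K_c)$. The ends of the one-dimensional moduli spaces show that $e=(e_c)$ is a cocycle in $\cC^0$. If $|c|=0$, then $e_c$ is an ordinary unit cocycle for $K_c$.

\begin{prop}\label{prop:smith}
Let $H$ have period $1$, let $b\in\RR$, and let $(K_c)$ be a monotone system such that
\begin{itemize}
\item[$(i)$] $\rho(K_c,H^{(p)})\leq b$ for all $c$;
\item[$(ii)$] $CF^{-|c|}(K_c)=0$ if $|c|\geq1$, and $CF^{-1}(K_c)=0$ if $|c|=0$.
\end{itemize}
Then $\displaystyle\min_{|c|=0}v(K_c)\leq p\,v(H)+b$.
\end{prop}

\begin{proof}
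By continuity we may assume that $H$ is non-degenerate. Fix $\delta>0$ and put $v_0=\min_{|c|=0}v(K_c)$. By $(ii)$ we have $e_c=0$ for $|c|\geq1$. For $|c|=0$ the cocycle $e_c$ is the only representative of the unit. Hence $\nu(e)=v_0$.

\medskip\noindent\textbf{Step 1. The coproduct.}
Let $S=\{z\in\CC\mid z^p\neq1\}$. The map $z\mapsto z^p-1$ presents $S$ as a branched cover of the cylinder $\CC^*$ with deck group $G$. The end at infinity has degree $p$ and is the input. The other $p$ ends have degree one and are the outputs. Pulling back $H_t\,dt$ gives a flat Hamiltonian connection on $S$.

Over $\cP(c,c')$ modify this connection on the input end by a homotopy from $K_{c'}$ to $H^{(p)}$ of loss less than $b+\delta$. Over a face $\cP(c,c'')\times\cM(c'',c')$ we use the concatenation of the data already chosen. Over a face $\cM(c,c'')\times\cP(c'',c')$ we use the data of the second factor. By $(i)$ and convexity these requirements can be met inductively and equivariantly. The perturbations needed for transversality can be taken so small that all solutions satisfy $E(u)\geq-b-\delta$.

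Let $CM^*(B)$ be the Morse cochain complex over $\Lambda$, and set
$$
\cD:=\big(CM^*(B)\otimes CF^*(H)^{\otimes p}\big)^G,
$$
where $G$ permutes the $p$ factors cyclically. Counting rigid solutions gives a chain map $\Psi:\cC\to\cD$. It has degree $2n(p-1)=2N$ and satisfies $\nu(\Psi)\geq-b-\delta$.

\medskip\noindent\textbf{Step 2. A class on the lens space.}
Let $\xi:CF^*(H)\to\Lambda$ be a chain map of degree zero with $\xi(e_H)=1$. Applying $\xi^{\otimes p}$ to $\Psi(e)$ gives a cocycle
$$
\beta_\xi\in CM^{2N}(B)^G=CM^{2N}(B/G).
$$
Its class does not depend on $\xi$. To see this, choose a graded space of cocycles $Z\subset CF^*(H)$ that contains $e_H$ and maps isomorphically onto the cohomology. Since $CM^*(B)$ is a bounded complex of free $\Lambda[G]$-modules, the inclusion $(CM^*(B)\otimes Z^{\otimes p})^G\subset\cD$ is a quasi-isomorphism. Finally, all the maps $\xi$ agree on $Z$.

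The class of $e_H$ has valuation $v(H)$ in the quotient of $CF^0(H)$ by the coboundaries. By the non-archimedean Hahn--Banach theorem in finite dimension, we can choose $\xi$ with $\nu(\xi)\geq-v(H)-\delta$. For this choice,
\begin{equation}\label{eq:beta}
\nu(\beta_\xi)\geq v_0-b-p\,v(H)-(p+1)\delta .
\end{equation}

\medskip\noindent\textbf{Step 3. Computing the class.}
Now take for $\xi$ the count of planes with input $H$ that pass through a fixed point of $M$. It satisfies $\xi(e_H)=1$ by \cite{PSS}. The coefficient of $c$ in $\beta_\xi$ then counts broken spheres with $p$ point constraints, parametrized by $\bigcup_{c'}\cP(c,c')\times\cW(c')$.

Let $\cQ(c)$ be the compactified space of gradient segments of duration $\tau\geq0$ that start at a point $w$ of the unstable manifold of $c$. It has dimension $|c|+1$, and its faces are
$$
\cP(c,c')\times\cW(c')\ \ (\tau=\infty),\qquad \cW(c)\ \ (\tau=0),\qquad \cM(c,c')\times\cQ(c').
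$$
Over the spaces $\cQ(c)$ choose equivariant Floer data on the sphere, with point constraints at the $p$-th roots of unity $z_0,\dots,z_{p-1}$, as follows.
\begin{itemize}
\item On the faces $\tau=\infty$ take the broken data above.
\item On the faces $\cM(c,c')\times\cQ(c')$ take the data of $\cQ(c')$.
\item On the face $\tau=0$ take the zero connection and the constraints $u(z_j)=y(g^jw)$, where $y$ is a generic map from $B$ to a coordinate ball in $M$.
\end{itemize}
The ends of the one-dimensional moduli spaces show that $\beta_\xi$ is cohomologous to the cocycle $\beta'$ that counts the solutions over the faces $\tau=0$.

These solutions are holomorphic spheres, weighted by their area. So $\nu(\beta')\geq0$, and the constant term of $\beta'$ counts the constant spheres, which are regular. They correspond to the points $w$ with
$$
y(w)=y(gw)=\dots=y(g^{p-1}w).
$$
Such points are the zeros of a generic section of the bundle over $B/G$ associated with the representation $\RR^{2n}\otimes(\RR[G]/\RR)$. This representation is a sum of $N$ non-trivial complex characters. Its Euler class is therefore non-zero in $H^{2N}(B/G;\FF_p)$.

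The Morse differential has coefficients in $\FF_p$, so taking the constant term is a chain map. Hence no cocycle cohomologous to $\beta'$ has positive valuation, and the right-hand side of \eqref{eq:beta} is at most $0$. Now let $\delta\to0$.
\end{proof}

\subsection{Block patterns.}
Fix $q\geq3$. A \emph{\textbf{pattern}} is a subset $\Pi\subset\ZZ/p$ such that the arcs $[x,x+q]\subset\RR/p\ZZ$, $x\in\Pi$, have disjoint interiors. We call these arcs blocks. They leave uncovered a set of length
$$
u(\Pi):=p-q\cdot\#\Pi .
$$

\begin{lem}\label{lem:blocks}
Let $p\geq2q$ and let $m\geq0$ be an integer with $m+1\leq p/2$. There are a free unitary action of $G$ on $B$, an invariant Morse--Smale pair, and patterns $\Pi_c$, defined for $|c|\leq2m+1$, such that
\begin{itemize}
\item[$(a)$] $\Pi_{gc}=\Pi_c-1$;
\item[$(b)$] $\Pi_c\subset\Pi_{c'}$ whenever $c'\prec c$;
\item[$(c)$] $u(\Pi_c)\leq u_0:=5q^3(m+1)$.
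\end{itemize}
\end{lem}

\begin{proof}
Put $a=\lfloor p/q\rfloor+1$. Let $g$ multiply the coordinate $w_j$ by $e^{2\pi i(a+j)/p}$ for $0\leq j\leq m$, and by $e^{2\pi i/p}$ for $m<j\leq N$. The action is free because $0<a+j<p$ for $j\leq m$. Let $B_0\subset B$ be the unit sphere in the first $m+1$ coordinates.

\medskip\noindent\textbf{Step 1. A pattern for each point of $B_0$.}
For $w\in B_0$ consider the $p$-periodic function
$$
f_w(t)=\sum_{j=0}^m w_je^{2\pi i(a+j)t/p}.
$$
It satisfies $f_{gw}(t)=f_w(t+1)$. For $l\in\ZZ/q$ let $\Sigma_l\subset\CC^*$ be the open sector $2\pi l/q<\arg z<2\pi(l+1)/q$. For $x\in\ZZ/p$ define the open set
$$
U_x:=\{w\in B_0\mid f_w(x+l)\in\Sigma_l\text{ for }l=0,\dots,q-1\}.
$$
Then $gU_{x+1}=U_x$. Moreover $U_x\cap U_{x+l}=\varnothing$ for $0<l<q$, since $\Sigma_l\cap\Sigma_0=\varnothing$. Thus $\Pi(w):=\{x\mid w\in U_x\}$ is a pattern.

We claim that $u(\Pi(w))\leq u_0$. Write $f_w(t)=e^{2\pi it/q}F_w(t)$, so that
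$$
F_w(t)=\sum_{j=0}^mw_je^{2\pi in_jt/pq},\qquad n_j=q(a+j)-p\in[1,q(m+1)].
$$
The integers $n_j$ are positive and distinct. So for each $l$ the function $\operatorname{Im}\big(e^{-2\pi il/q}F_w\big)$ is a non-zero real trigonometric polynomial of period $pq$ and degree at most $q(m+1)$. It has at most $2q(m+1)$ zeros in the interval $[-q,p+q]$, which is shorter than a period.

Call an integer $y\in[0,p)$ good if none of these $q$ functions vanishes on $[y-q,y+q]$. The number of integers in $[0,p)$ that are not good is at most $(2q+1)\cdot2q^2(m+1)\leq u_0$.

If $y$ is good, then $F_w$ stays in a single sector $\Sigma_l$ on $[y-q,y+q]$. Hence $f_w(y')\in\Sigma_{l+y'}$ for every integer $y'$ in this interval. Take the integer $x\in(y-q,y]$ with $x\equiv-l\pmod q$. Then $w\in U_x$, and the block $[x,x+q]$ contains $[y,y+1]$. This proves the claim.

\medskip\noindent\textbf{Step 2. The Morse function.}
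By Step 1, the open sets $\bigcap_{x\in\Pi}U_x$, taken over the patterns with $u(\Pi)\leq u_0$, cover $B_0$. Choose an invariant Morse--Smale pair on $B_0$ such that, for each $c$, the set $\{c\}\cup\{c'\mid c'\prec c\}$ lies in one member of this cover. One obtains such a pair from the handle decomposition associated with a sufficiently fine triangulation of $B_0/G$.

The invariant function $\sum_{j>m}j|w_j|^2$ on $B$ is Morse--Bott. Its minimum set is $B_0$, and its other critical manifolds are circles of index $2j\geq2m+2$. Perturb it equivariantly to get a Morse--Smale pair on $B$ for which $B_0$ is invariant under the flow and carries the gradient lines just chosen. The critical points of index at most $2m+1$ are then exactly those in $B_0$. For them put
$$
\Pi_c:=\Pi(c)\cap\bigcap_{c'\prec c}\Pi(c').
$$
Properties $(a)$ and $(b)$ follow from this formula, and $(c)$ follows from the choice of the pair on $B_0$.
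\end{proof}

\subsection{The main estimate.}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:main}}]
Let $H$ be a Hamiltonian of period $1$ that generates $\phi$ and vanishes near integer times. Denote its flow by $\phi^t_H$, and put $A=\int_0^1\max_M|H_t|\,dt$. Let $m=\lceil I(\theta)\rceil+1$, so that $2m+2>I(\theta)+2$. If $C$ is large enough, the assumption $p\geq C(I(\theta)+1)$ allows us to apply Lemma~\ref{lem:blocks}. We construct a monotone system on the resulting sphere.

\medskip\noindent\textbf{Step 1. Critical points of index at most $2m+1$.}
Choose a Hamiltonian $F$ on $[0,q]\times M$ that vanishes near the endpoints, generates $\phi^{-q}$, and satisfies $\int_0^q\max_M|F_t|\,dt\leq\eta q$. Then the flow of
$$
Q_t:=H_t+F_t\circ(\phi_H^t)^{-1},\qquad t\in[0,q],
$$
is a loop. For a pattern $\Pi$ let $P^\Pi$ be the Hamiltonian of period $p$ that equals $Q_{t-x}$ on each block $[x,x+q]$ and vanishes elsewhere. It generates the identity, and $P^{\Pi-1}=gP^\Pi$. Moreover,
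\begin{align}
\int_0^p\max_M|P^\Pi_t-H_t|\,dt&\leq\eta p+A\,u(\Pi),\label{eq:near}\\
\int_0^p\max_M|P^\Pi_t-P^{\Pi'}_t|\,dt&\leq(A+\eta)\big(u(\Pi)-u(\Pi')\big)\quad\text{if }\Pi\subset\Pi'.\label{eq:nested}
\end{align}

Put $\delta=1/(6m+4)$. For $|c|\leq2m+1$ choose, equivariantly, a non-degenerate perturbation $P_c$ of $P^{\Pi_c}$ to which Lemma~\ref{lem:window} applies and for which $\int_0^p\max_M|P_c-P^{\Pi_c}|\,dt<\delta$. Set
$$
K_c:=P_c\big[(A+\eta)\,u(\Pi_c)+3\delta|c|\big].
$$
By \eqref{eq:nested} and Lemma~\ref{lem:blocks}$(b)$, we have $\rho(K_{c'},K_c)\leq2\delta-3\delta<0$ for $c'\prec c$. By Lemma~\ref{lem:window}, $CF^j(K_c)=0$ for $j<0$. Finally, \eqref{eq:near} and \eqref{eq:lip} give
\begin{align}
\rho(K_c,H^{(p)})&\leq b_0:=\eta p+(2A+\eta)u_0+1,\label{eq:b0}\\
v(K_c)&\geq v(H^{(p)})-\eta p-Au_0-1.\label{eq:v0}
\end{align}

\medskip\noindent\textbf{Step 2. The remaining critical points.}
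Since $d(\theta,\phi^p)<\ve$, there is a Hamiltonian $K$ of period $p$ that generates $\theta$ and satisfies $\int_0^p\osc(K_t-H_t)\,dt<\ve$. After adding a constant and perturbing, we get a non-degenerate $K'$ to which Lemma~\ref{lem:window} applies, with
$$
\rho(K',H^{(p)})<\ve/2,\qquad\rho(H^{(p)},K')<\ve/2 .
$$
The same inequalities hold for all the Hamiltonians $g^jK'$. Pick a representative $c$ in each orbit of critical points of index at least $2m+2$, and set
$$
K_{g^jc}:=(g^jK')\big[b_0+\ve|c|\big].
$$

Let $c'\prec c$ with $|c|\geq2m+2$. If $|c'|\geq2m+2$, then $\rho(K_{c'},K_c)<\ve-\ve(|c|-|c'|)\leq0$. If $|c'|\leq2m+1$, then \eqref{eq:b0} gives $\rho(K_{c'},K_c)<\ve/2-\ve|c|<0$. So $(K_c)$ is a monotone system.

For $|c|\geq2m+2$ we have $CF^{-|c|}(K_c)=0$, by Lemma~\ref{lem:window} and the choice of $m$. Since every index is at most $2N+1$, we also have $\rho(K_c,H^{(p)})\leq b_0+2np\,\ve$ for all $c$.

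\medskip\noindent\textbf{Step 3. Conclusion.}
Proposition~\ref{prop:smith} and \eqref{eq:v0} yield
$$
v(H^{(p)})-p\,v(H)\leq2np\,\ve+2\eta p+(3A+\eta)u_0+2 .
$$
The same argument applies to $\phi^{-1}$, $\theta^{-1}$ and $\overline H$, with the same constants. Adding the two inequalities gives
$$
p\,\gamma_p(\phi)-\gamma_p(\phi^p)\leq4np\,\ve+4\eta p+2(3A+\eta)u_0+4 .
$$
Now $\gamma_p(\phi^p)\leq\|\phi^p\|\leq\eta p+q\|\phi\|$ and $u_0\leq5q^3(I(\theta)+3)$. Dividing by $p$ proves the proposition, with $C$ depending only on $H$, $q$ and $\eta$.
\end{proof}

\section{Applications}

\subsection{Approximate distortion.}
Let $\Gamma\subset\Ham(M,\omega)$ be a finitely generated subgroup with word norm $|\cdot|_\Gamma$. By subadditivity, $L\leq\mathrm{const}\cdot|\cdot|_\Gamma$ on $\Gamma$. So Theorem~\ref{thm:length} has the following consequence, in which $\phi$ need not belong to $\Gamma$.

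\begin{cor}\label{cor:words}
Let $\phi\in\Ham(M,\omega)$ and $0<\ve<\gamma_*(\phi)/4n$. There is $c>0$ such that, for all large $k$, every $\psi\in\Gamma$ with $d(\psi,\phi^k)<\ve$ satisfies $|\psi|_\Gamma\geq ck$.
\end{cor}

Taking $\phi\in\Gamma$ and $\psi=\phi^k$ shows that no element other than the identity is distorted. More is true: the identities that produce distortion in the Heisenberg and Baumslag--Solitar groups cannot hold even asymptotically.

\begin{cor}
For all $\phi,\alpha,\beta\in\Ham(M,\omega)$,
$$
\liminf_{j\to\infty}d\big([\alpha^j,\beta^j],\phi^{j^2}\big)\geq\frac{\gamma_*(\phi)}{4n},\qquad
\liminf_{j\to\infty}d\big(\alpha^j\beta\alpha^{-j},\phi^{2^j}\big)\geq\frac{\gamma_*(\phi)}{4n}.
$$
\end{cor}

\begin{proof}
The words in $\alpha$ and $\beta$ have length $O(j)$, so Corollary~\ref{cor:words} applies.
\end{proof}

\subsection{Hofer geometry.}
Keeping $\psi$ fixed in Theorem~\ref{thm:length}, we obtain

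\begin{cor}
For all $\phi,\psi\in\Ham(M,\omega)$,
$$
\liminf_{k\to\infty}d(\phi^k,\psi)\geq\frac{\gamma_*(\phi)}{4n}.
$$
In particular, $\inf_{k\geq1}\|\phi^k\|>0$ whenever $\phi\neq\mathrm{id}$.
\end{cor}

\begin{proof}
The inequality $L(\psi)\geq ck$ fails for large $k$, which gives the first assertion. With $\psi=\mathrm{id}$ and Lemma~\ref{lem:positive}, it shows that a map $\phi\neq\mathrm{id}$ has infinite order and that its large iterates stay away from the identity. The finitely many remaining iterates have positive Hofer norm.
\end{proof}

\end{document}
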